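# Random triangular groups are measure equivalence superrigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a random triangular group at density $1/3<d<1/2$. We prove that, with probability tending to one, every measurable cocycle from an ergodic probability measure preserving action of Γ into Γ is cohomologous to the trivial homomorphism or to the identity. No integrability is assumed. It follows that every countable group measure equivalent to Γ is virtually isomorphic to Γ. To our knowledge these are the first infinite word-hyperbolic groups with this property.

## 1. Introduction

Two countable groups are *measure equivalent* (ME) if they have commuting free measure preserving actions on a nonzero standard measure space, each with a fundamental domain of finite measure. Such a space is a *coupling*. A group is *ME-superrigid* if every countable group ME to it is isomorphic to it up to finite kernels and finite index.

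We settle the following problem: **is there an infinite hyperbolic group that is ME-superrigid?** We show that a random group is an example.

Let $S$ be a set of $n$ generators, let $L=S\sqcup S^{-1}$, and let $\mathcal W$ be the set of cyclically reduced words of length three. Fix $d\in(1/3,1/2)$. Put each word of $\mathcal W$ into $R$ independently with probability $p=n^{3d-3+o(1)}$, and set
$$\Gamma=\langle S\mid R\rangle .$$
This is the binomial form of Żuk's triangular model [Zu, ALS]. We write *a.a.s.* for "with probability tending to 1 as $n\to\infty$", and *p.m.p.* for "probability measure preserving". A.a.s. Γ is torsion-free, non-elementary hyperbolic, and has property (T) [Zu, Ol, KK, ALS].

### Best previous results

* Furman [Fu] determined the ME classes of higher rank lattices. ME-superrigidity is known, among other examples, for most mapping class groups (Kida [Ki]), for $\mathrm{Out}(F_N)$ with $N\ge3$ (Guirardel–Horbez [GH]), and for Higman groups on at least five generators (Horbez–Huang [HH]). These proofs exploit commuting subgroups or Baumslag–Solitar subgroups, of a kind that hyperbolic groups do not contain.
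* For hyperbolic groups, the rigidity theorems we know of assume that the coupling is integrable. Bader, Furman and Sauer [BFS] classify the groups that are $L^1$-ME to a cocompact real hyperbolic lattice. Using Fisher–Hitchman [FH], they obtain an $L^2$ version for $Sp(m,1)$. Such lattices are not ME-superrigid, since all lattices in one Lie group are ME.
* Infinitely many ME classes of hyperbolic groups with property (T) are constructed in [FS], using the proportionality of $\ell^2$-Betti numbers [Ga]. This invariant cannot separate random triangular groups, whose only nonzero $\ell^2$-Betti number is the second.
* For random groups with a fixed number of relators, *isomorphism* rigidity is due to Kapovich–Schupp–Shpilrain [KSS] for one relator and to Kapovich [Ka] in general. In the triangular model, Druţu and Mackay [DM] distinguish quasi-isometry classes when the numbers of generators are very different.

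### New results

**Theorem A.** *Fix $1/3<d<1/2$. A.a.s. the following hold.*

1. *Every countable group ME to Γ has a homomorphism to Γ with finite kernel and image of finite index.*
2. *Consider any free ergodic p.m.p. action of Γ and any free ergodic p.m.p. action of a countable group. If they are stably orbit equivalent, or have isomorphic crossed product von Neumann algebras, then they are virtually conjugate.*
3. *Every homomorphism from a finite index subgroup of Γ to Γ is trivial or is conjugation by an element of Γ. In particular, $\mathrm{Out}(\Gamma)=1$ and Γ is its own abstract commensurator.*

*Moreover, two independent random triangular groups, with fixed densities in $(1/3,1/2)$ and numbers of generators tending to infinity, are a.a.s. not ME. This includes the case of equal parameters.*

The range of densities is optimal apart from its endpoints: a.a.s. Γ is free for $d<1/3$ and finite for $d>1/2$ [Zu, ALS]. We make no claim about Gromov's model with long relators, or about quasi-isometries.

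Groups act on standard probability spaces $(X,\mu)$ on the right. A *cocycle* is a measurable map $c:X\times\Gamma\to H$ with $c(x,gh)=c(x,g)c(xg,h)$. All such identities are understood almost everywhere.

**Theorem B.** *Fix $1/3<d<1/2$.*

*(a) A.a.s., for every p.m.p. action of Γ on $X$ and every cocycle $c:X\times\Gamma\to\Gamma$, there are an invariant measurable partition $X=X_0\sqcup X_1$ and a measurable map $a:X\to\Gamma$ such that*
$$c(x,g)=a(x)\,a(xg)^{-1}\ \text{ on }X_0,\qquad c(x,g)=a(x)\,g\,a(xg)^{-1}\ \text{ on }X_1 .$$

*(b) Fix $\delta$ and $D$. Let $H=H_n$ be a torsion-free group, chosen independently of $R$, that is $\delta$-hyperbolic for a generating set of size at most $n^D$. A.a.s., uniformly in $H$, every cocycle into $H$ over every p.m.p. action of Γ has the form $a(x)a(xg)^{-1}$.*

### The method

The starting point is Masai's proof [Ma], which builds on [CM], that a random mapping class is minimal in its commensurability class. There, a hidden symmetry forces a coincidence between different parts of the random data. Revealing one part leaves few candidates for the coincidence, and the remaining randomness misses all of them.

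We apply this idea with relators in place of the steps of a random walk. Section 3 uses hyperbolicity to make an arbitrary cocycle bounded on most edges. This leaves only $\exp(O(n\log n))$ candidates for its behaviour around a vertex, against $n^{3d+o(1)}$ independent relators. Section 4 shows that the only coincidence that can occur often is that of a relator with itself. Section 5 turns this coincidence into a cohomology with the identity.

Several tools are borrowed. Lemma 2.3 is a form of Żuk's spectral argument [Zu]. Comparing random walks of different lengths goes back to Gromov [Gr]. The predimension in Section 4 comes from Hrushovski's constructions and the model theory of sparse random graphs [SS, BS]. Lemma 4.3 adapts the "pinning" argument of [RT].

## 2. Preliminaries

A *constant* may depend on $d$ and on previously named constants, but not on $n$, $R$, the action or the cocycle. Terms $o(1)$ are uniform in the same sense, and $n$ is always large. *Most* means outside a set of measure $o(1)$.

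Word metrics are written $\operatorname{dist}$, and $|h|=\operatorname{dist}(1,h)$. We use $\delta$-hyperbolicity in the form $(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta$. Equivalently,
$$\operatorname{dist}(x,z)+\operatorname{dist}(y,o)\le\max\{\operatorname{dist}(x,y)+\operatorname{dist}(z,o),\ \operatorname{dist}(y,z)+\operatorname{dist}(x,o)\}+2\delta. \tag{1}$$

**Fact 2.1** ([Zu, Ol]; see [ALS, §3]). *There is a constant $C_0$ such that a.a.s. every word of length $\ell$ representing $1$ in Γ has area at most $C_0\ell$. A.a.s. Γ is torsion-free and has Euler characteristic $1-n+|R|$.*

Hence Γ is $\delta$-hyperbolic for a constant $\delta$ [BH, III.H.2]. Its Euler characteristic exceeds 1, so it is non-elementary. In particular it is ICC: every nontrivial conjugacy class is infinite.

We have $|\mathcal W|=(1+o(1))|L|^3$, and a.a.s. $|R|=(1+o(1))p|\mathcal W|$. Suppose $Y$ is a sum of independent variables with values in $[0,6]$, and $\mathbb EY=O(p|\mathcal W|)$. For each fixed $\varepsilon>0$, Bernstein's inequality gives
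$$\mathbb P\big(Y>\mathbb EY+\varepsilon p|\mathcal W|\big)\le\exp(-n^{3d+o(1)}). \tag{2}$$
Since $3d>1$, this survives a union bound over $\exp(O(n\log n))$ events.

### Corners

A word $r\in\mathcal W$ has six *corners*, counted with multiplicity. They are the triples $(u,t,v)\in L^3$ such that $utv^{-1}$ is a cyclic permutation of $r^{\pm1}$. If $r\in R$, then $ut=v$ in Γ.

Let $\rho$ be the law of a uniformly random corner of a uniformly random relator. We also write $\rho$ for the law of the pair $(u,v)$. The law of the corner is invariant under
$$(u,t,v)\mapsto(v,t^{-1},u),\qquad (u,t,v)\mapsto(u^{-1},v,t). \tag{3}$$
So $u$, $t$ and $v$ have the same symmetric law $\pi$, and the pair $(u^{-1},t)$ has law $\rho$. We write $\pi^2$ for the product measure on $L\times L$. The *link walk* is the reversible Markov chain on $L$ with transition probabilities $\rho(u,v)/\pi(u)$.

**Lemma 2.2.** *A.a.s. $\pi(u)=(1+o(1))/|L|$ for all $u$, and the link walk has norm at most $\lambda:=n^{-(3d-1)/3}$ on the functions of mean zero in $L^2(\pi)$.*

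*Proof.* Let $\mathsf M_r(u,v)$ count the corners of $r$ of the form $(u,\cdot,v)$. Put $\mathsf M=\sum_{r\in R}\mathsf M_r$ and $\Delta=6p|L|^2=n^{3d-1+o(1)}$. The diagonal entries of $\mathbb E\mathsf M$ vanish, and the others equal $6p(|L|+O(1))$. So $\|\mathbb E\mathsf M-\Delta\Pi\|=O(\Delta/n)$, where $\Pi$ is the orthogonal projection onto the constants.

Each $\mathsf M_r$ is symmetric and nonnegative, with entries summing to 6. Hence $\|\mathsf M_r\|\le6$, and bounding row sums gives $\|\sum_{r\in\mathcal W}p\,\mathsf M_r^2\|\le6\Delta$. Apply the matrix Bernstein inequality [Tr] to $\mathsf M$ and the scalar one to its row sums. With probability $1-O(n^{-2})$,
$$\|\mathsf M-\Delta\Pi\|=O(\sqrt{\Delta\log n}),$$
and every row sum is $\Delta+O(\sqrt{\Delta\log n})$. The symmetrically normalized matrix is therefore within $O(\sqrt{\log n/\Delta})=o(\lambda)$ of the rank one matrix $\Pi$. ∎

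From now on we assume the conclusions of Fact 2.1 and Lemma 2.2. For maps $\phi,\psi$ from $L$ to a Hilbert space, with means and norms taken with respect to $\pi$, we have
$$\big|\mathbb E_\rho\langle\phi(u),\psi(v)\rangle-\langle\mathbb E\phi,\mathbb E\psi\rangle\big|\le\lambda\,\|\phi-\mathbb E\phi\|_2\,\|\psi-\mathbb E\psi\|_2 . \tag{4}$$
A *rectangle* is a set $U\times V\subset L\times L$. By (4) and inclusion–exclusion,
$$|\rho(E)-\pi^2(E)|\le2^j\lambda\quad\text{if $E$ is a union of $j$ rectangles.} \tag{5}$$
Fix a constant integer $k$ with $\lambda^k\le\min\pi$. From any starting point, the law of the link walk after $k$ steps is at most $2\pi$.

For a unitary representation $\sigma$ of Γ, write $\sigma(\pi)=\sum_u\pi(u)\sigma(u)$.

**Lemma 2.3.** *If $\sigma$ has no nonzero invariant vector, then $\|\sigma(\pi)\|\le2\lambda$. Moreover, for all vectors $\xi$ and $(\eta_t)_{t\in L}$,*
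$$\big|\mathbb E_\rho\langle\sigma(u^{-1})\xi,\eta_t\rangle\big|\le3\lambda\,\|\xi\|\max_t\|\eta_t\| . \tag{6}$$

*Proof.* The operator $F=\sigma(\pi)$ is a self-adjoint contraction. Apply (4) with $\phi(u)=\psi(u)=\sigma(u)\xi$. Since $u^{-1}v=t$, we get
$$|\langle(F-F^2)\xi,\xi\rangle|\le\lambda\langle(1-F^2)\xi,\xi\rangle .$$
So every $z\neq1$ in the spectrum satisfies $|z|\le\lambda(1+z)\le2\lambda$. If 1 were in the spectrum, it would be isolated and hence an eigenvalue. An eigenvector would be invariant, because $\pi$ has full support. Thus $\|F\|\le2\lambda$. Now (6) follows from (4), since $(u^{-1},t)$ has law $\rho$. ∎

## 3. Making a cocycle bounded on most edges

In this section $H$ is any group with a $\delta$-hyperbolic word metric. It may depend on $R$. Put $N=2k+2$ and $T_0=\lceil100N(\delta+1)\rceil$.

**Lemma 3.1.** *Uniformly over all maps $f,g:L\to H$ and all $T\ge T_0$,*
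$$\pi^2\{\operatorname{dist}(f(u),g(v))>1.1T\}\le\rho\{\operatorname{dist}(f(u),g(v))>T\}+o(1).$$

*Proof.* View the pairs $(u,v)$ as edges, with weights $\rho(u,v)$, of a bipartite graph on $L\sqcup L$. Map the left side to $H$ by $f$ and the right side by $g$. Put $\Phi(\varepsilon)=\frac12(\varepsilon/4)^{k+1}$.

*Claim. Every edge set $E$ of weight at least $\varepsilon$ has a subset $E'$ of weight at least $\Phi(\varepsilon)$ such that any two endpoints of edges of $E'$ are joined by a path of at most $N$ edges of $E$.*

Repeatedly delete a vertex $y$, with its edges, if its remaining $E$-edges weigh less than $\varepsilon\pi(y)/4$. At most $\varepsilon/2$ of the weight is deleted, so some vertex survives. Start the walk on the full bipartite graph there. With probability at least $(\varepsilon/4)^{k+1}$, its first $k+1$ edges are surviving edges of $E$. The law of its $(k+1)$-st edge is at most $2\rho$. So the set $E'$ of last edges of these walks proves the claim.

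Call an edge *short* if $\operatorname{dist}(f(u),g(v))\le T$. Let $E$ be a set of short edges of weight at least $\varepsilon$, and take $E'$ as in the claim. The images of its endpoints all lie within $NT$ of one point $o$. By the pigeonhole principle, there are numbers $a,b$ and a set $E''\subset E'$ of weight at least $\Phi(\varepsilon)/(40N)^2$ on which
$$\operatorname{dist}(o,f(u))\in[a,a+T/40],\qquad\operatorname{dist}(o,g(v))\in[b,b+T/40].$$
On $E''$ we have $(f(u)|g(v))_o\ge(a+b-T)/2$.

Apply the claim to $E''$. This gives a subset of weight at least a constant $\varepsilon'=\varepsilon'(\varepsilon)>0$. Let $U$ and $V$ be its sets of left and right endpoints. Any $u\in U$ and $v\in V$ are joined by at most $N$ edges of $E''$. Hyperbolicity gives $(f(u)|g(v))_o\ge(a+b-T)/2-N\delta$, and so
$$\operatorname{dist}(f(u),g(v))\le T+T/20+2N\delta\le1.1T\quad\text{on }U\times V.$$

Repeat this construction with $E$ the set of short edges not yet covered. At most $1/\varepsilon'$ such rectangles cover all short edges except a set of weight less than $\varepsilon$. By (5), the lemma holds with error $\varepsilon+2^{1/\varepsilon'}\lambda$. Finally, $\varepsilon$ is arbitrary and $\lambda\to0$. ∎

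**Lemma 3.2.** *Let $\nu$ be a finitely supported probability measure on $H$. Suppose $T\ge T_0$, $0<\varepsilon\le1$, and $(\nu\otimes\nu)\{\operatorname{dist}>T\}\le\varepsilon$. Then some ball of radius $0.55T$ has measure at least $1-2\sqrt\varepsilon$.*

*Proof.* Let $\ell$ be maximal with $\nu\{|y|\ge\ell\}\ge\sqrt\varepsilon$. Some $y$ with $|y|\ge\ell$ satisfies $\nu\{y':\operatorname{dist}(y,y')>T\}\le\sqrt\varepsilon$. So all $y'$ outside a set of measure at most $2\sqrt\varepsilon$ satisfy $|y'|\le|y|$ and $\operatorname{dist}(y,y')\le T$.

If $|y|\le T/2$, centre the ball at 1. Otherwise let $z$ lie on a geodesic from $y$ to 1, at distance $j=\lfloor T/2\rfloor$ from $y$. For $y'$ as above, (1) gives
$$\operatorname{dist}(y',z)+|y|\le\max\{T+|y|-j,\ |y|+j\}+2\delta .$$
Thus $\operatorname{dist}(y',z)\le T/2+1+2\delta\le0.55T$. ∎

**Proposition 3.3.** *Let Γ act ergodically on $(X,\mu)$, preserving $\mu$. Every cocycle $c:X\times\Gamma\to H$ is cohomologous to a cocycle $c'$ with*
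$$(\mu\otimes\pi)\{(x,u):|c'(x,u)|>3T_0\}=o(1).$$

*Proof.* For a measurable map $a:X\to H$, put $a_x(u)=c(x,u)a(xu)$. For a corner $(u,t,v)$ we have $a_x(v)=c(x,u)\,a_{xu}(t)$. Given two such maps $a$ and $b$, define
$$e_{a,b}(T)=(\mu\otimes\pi)\{\operatorname{dist}(a(x),b_x(u))>T\},\qquad e_{a,b}(T;x)=\rho\{\operatorname{dist}(a_x(u),b_x(v))>T\}.$$
It suffices to find $b$ with $e_{b,b}(3T_0)=o(1)$, and to take $c'(x,g)=b(x)^{-1}c(x,g)b(xg)$.

*Step 1: concentration.* We claim that
$$\|e_{a,b}(T;\cdot)-e_{a,b}(T)\|_{L^2(X)}\le3\lambda. \tag{7}$$
Let $\eta_t$ be the indicator of $\{y:\operatorname{dist}(a(y),b_y(t))>T\}$. Then $e_{a,b}(T;x)=\mathbb E_\rho\,\eta_t(xu)$, and this function has mean $e_{a,b}(T)$. Its inner product with a real function $h$ of mean zero is
$$\mathbb E_\rho\int h(yu^{-1})\,\eta_t(y)\,d\mu(y).$$
By ergodicity, the representation on $L^2_0(X)$ has no nonzero invariant vector. Projecting $\eta_t$ to $L^2_0(X)$ and applying (6) proves (7).

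*Step 2: recentring.* Suppose $T\ge T_0$ and $e_{a,a}(T)\le\varepsilon\le1/100$. We construct $b$ with
$$e_{b,a}(0.61T)\le2\sqrt\varepsilon+o(1),\qquad e_{b,b}(1.22T)=o(1). \tag{8}$$
By (7) and Lemmas 3.1 and 3.2, for most $x$ there is a point $b(x)$ such that
$$U_x=\{v\in L:\operatorname{dist}(b(x),a_x(v))>0.61T\}$$
has $\pi(U_x)\le2\sqrt\varepsilon+o(1)\le1/4$. Choose $b(x)$ as a function of $a_x\in H^L$, so that $b$ is measurable. Put $b(x)=1$ where no such point exists. This gives the first bound in (8).

Let $\varphi(x,u)$ be the probability that $v\in U_x$, for a random corner $(u,t,v)$ with given first entry $u$. By Lemma 2.2, $\|\varphi(x,\cdot)-\pi(U_x)\|_2\le\lambda$. Hence $\varphi(x,u)<1/2$ for most $(x,u)$. The map $(x,u)\mapsto(xu,u^{-1})$ preserves $\mu\otimes\pi$, so also $\varphi(xu,u^{-1})<1/2$ for most $(x,u)$. By (3), $\varphi(xu,u^{-1})$ is the probability that $t\in U_{xu}$, given $u$.

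Therefore, for most $(x,u)$, some corner $(u,t,v)$ has $v\notin U_x$ and $t\notin U_{xu}$. The point $a_x(v)=c(x,u)a_{xu}(t)$ is then within $0.61T$ of both $b(x)$ and $b_x(u)$. This proves the second bound.

*Step 3: shrinking.* Let $T\ge T_0$ be the least integer for which some $a$ has $e_{a,a}(T)\le1/100$. Such an integer exists because $|c(x,u)|$ is finite. Step 2 gives $b$ with $e_{b,b}(1.22T)=o(1)$. If $T<2T_0$, we are done. Suppose that $T\ge2T_0$.

Apply Step 2 to $b$, with $\varepsilon=o(1)$. Since $0.61\cdot1.22<0.75$, we get $b'$ with $e_{b',b}(0.75T)=o(1)$. By (7) and Lemma 3.1, for most $x$,
$$\pi^2\{\operatorname{dist}(b'_x(u),b_x(v))>0.825T\}=o(1).$$
Fix such an $x$, and take $u,u',v,v'$ independent with law $\pi$. By (1), with probability $1-o(1)$,
$$\operatorname{dist}(b'_x(u),b'_x(u'))+\operatorname{dist}(b_x(v),b_x(v'))\le1.65T+2\delta\le1.7T.$$
The two summands are independent. So one of them exceeds $0.85T$ with probability only $o(1)$. By Lemma 3.2, one of the maps $b'_x,b_x$ sends most of $L$ into a ball of radius $0.47T$. Thus $e_{b',b'}(0.94T;x)=o(1)$ or $e_{b,b}(0.94T;x)=o(1)$.

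One of these two alternatives holds on a set of measure at least $1/3$. By (7), $e_{b',b'}(0.94T)=o(1)$ or $e_{b,b}(0.94T)=o(1)$. Since $T_0\le\lceil0.94T\rceil<T$, this contradicts the choice of $T$. ∎

## 4. A relator coincides only with itself

**Proposition 4.1.** *For all constants $C,\varepsilon>0$ there is a constant $K_0$ such that a.a.s. the following holds. For all maps $f,g$ from $L$ to the ball of radius $C$ in Γ, there is a set $A\subset\Gamma$ with $|A|\le K_0$ and*
$$\rho\{\text{every geodesic from $f(u)$ to $g(v)$ meets }A\cup Au\}\ge1-\varepsilon .$$

The maps $f$ and $g$ may depend on $R$. The translate $Au$ is needed: if $f(u)=u$ and $g(v)=v$, then the edge labelled $t$ joins these two points directly.

### 4.1. A rank function on sets of generators

Put $\alpha=3-3d$, so that $\alpha>3/2$. Fix $3/2<\beta<\beta'<\alpha$ with $\beta$ rational, and a positive integer $q$ with $q\beta\in\mathbb Z$. Fix $\zeta>0$ with $\alpha-3\zeta>\beta'$. Call $Y\subset S$ *small* if $|Y|\le n^\zeta$.

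The *support* of a word, or of a set of words, is the set of generators occurring in it with either sign. Let $R[Y]$ be the set of relators supported in $Y$. For small $Y$, define
$$\operatorname{pd}(Y)=|Y|-\beta\,|R[Y]|,\qquad\operatorname{rk}(Y)=\min\{\operatorname{pd}(Y'):Y'\supset Y\text{ small}\}.$$
Both functions take values in $\frac1q\mathbb Z$.

**Lemma 4.2.** *Put $\kappa=1-\beta/\beta'$.*

*(i) A.a.s. $\operatorname{pd}(Y)\ge\kappa|Y|$ for all small $Y$.*

*(ii) For each fixed $j$, a.a.s. all but $o(n^j)$ of the $j$-element subsets of $S$ have rank $j$.*

*Proof.* Let $1\le i\le n^\zeta$. The probability that some $i$-element set supports more than $i/\beta'$ relators is at most
$$n^i(8i^3p)^{i/\beta'}\le\big(n^{1-(\alpha-3\zeta)/\beta'+o(1)}\big)^i .$$
The sum over $i$ is $o(1)$. This proves (i).

Assume (i), and suppose $|J|=j$ and $\operatorname{rk}(J)<j$. Then $J$ lies in a set of size $j+i\le j/\kappa$ that supports $e=\lfloor i/\beta\rfloor+1$ distinct relators. For fixed $J$ and $i$, this has probability $O(n^ip^e)=o(1)$, since $i<\beta e$ and $\beta<\alpha$. There are boundedly many values of $i$. Markov's inequality gives (ii). ∎

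Assume (i). We use the rank only on sets of bounded size. Any set attaining the minimum in $\operatorname{rk}(Y)$ has size at most $|Y|/\kappa$, so all the unions below are small. Direct counting gives
$$\operatorname{pd}(Y\cup Y')+\operatorname{pd}(Y\cap Y')=\operatorname{pd}(Y)+\operatorname{pd}(Y')-\beta\,\big|R[Y\cup Y']\setminus(R[Y]\cup R[Y'])\big|. \tag{9}$$
The rank is monotone, and $0\le\operatorname{rk}(Y)\le|Y|$. Applying (9) to minimizers gives the following two facts.

* The rank is submodular: $\operatorname{rk}(Y\cup Y')+\operatorname{rk}(Y\cap Y')\le\operatorname{rk}(Y)+\operatorname{rk}(Y')$.
* If $Y\subset Y'$, the union of a minimizer for $Y$ and a minimizer for $Y'$ is a minimizer for $Y'$.

So each $Y$ has a largest minimizer $\operatorname{cl}(Y)$, and $\operatorname{cl}$ is monotone. Every small set strictly containing $\operatorname{cl}(Y)$ has strictly larger $\operatorname{pd}$.

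### 4.2. Frames and witnesses

Let $K$ and $M$ be positive integer constants. A *$K$-frame* consists of sets $B\subset Z_u\subset S$, for $u\in L$, with $|Z_u|\le K$. There are $\exp(O(n\log n))$ frames.

Given a frame and a triple $\tau=(u,t,v)\in L^3$, put $Z_\tau=Z_u\cup Z_v\cup\operatorname{supp}t$. A *witness* for $\tau$ is either of the following:

* the empty set, provided that $Z_u\cap Z_v\ne B$ or $\operatorname{supp}t\subset Z_u\cup Z_v$;
* a set $Q\subset\mathcal W$ of at most $M$ words, none supported in $Z_u$ and none supported in $Z_v$, such that $|\operatorname{supp}Q\setminus Z_\tau|<\beta|Q|$.

This definition does not involve $R$.

**Lemma 4.3.** *Given constants $C,M,\varepsilon>0$, there is a constant $K$ such that a.a.s. the following holds. For every family $(W_u)_{u\in L}$ of subsets of $S$ of size at most $C$, there is a $K$-frame with $W_u\subset Z_u$ for which at most $\varepsilon|L|^3$ triples have a witness contained in $R$.*

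*Proof.* Let $u_1,u_2,\dots$ be independent and uniform in $L$. Put
$$h(j)=\mathbb E\operatorname{rk}(W_{u_1}\cup\dots\cup W_{u_j}).$$
The increments of $h$ lie in $[0,C]$. By telescoping, some $j<\lceil2qC/\varepsilon\rceil$ satisfies
$$2h(j+1)-h(j)-h(j+2)\le\varepsilon/(2q).$$
Hence there is a union $B_0$ of $j$ members of the family such that the defect
$$\operatorname{rk}(B_0\cup W_u)+\operatorname{rk}(B_0\cup W_v)-\operatorname{rk}(B_0)-\operatorname{rk}(B_0\cup W_u\cup W_v)$$
has average at most $\varepsilon/(2q)$ over $(u,v)\in L^2$. The defect is a nonnegative multiple of $1/q$. So it vanishes for all but a proportion $\varepsilon/2$ of the pairs.

Put $B=\operatorname{cl}(B_0)$ and $Z_u=\operatorname{cl}(B_0\cup W_u)$. This is a $K$-frame, for a constant $K$. Take a pair $(u,v)$ of defect zero, and put $Y=Z_u\cup Z_v$. Then
$$\begin{aligned}\operatorname{rk}(B_0\cup W_u\cup W_v)\le\operatorname{rk}(Y)\le\operatorname{pd}(Y)&\le\operatorname{pd}(Z_u)+\operatorname{pd}(Z_v)-\operatorname{pd}(Z_u\cap Z_v)\\&\le\operatorname{pd}(Z_u)+\operatorname{pd}(Z_v)-\operatorname{pd}(B).\end{aligned}$$
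The two ends are equal, so equality holds throughout. Consequently
$$Z_u\cap Z_v=B,\qquad R[Y]=R[Z_u]\cup R[Z_v],\qquad\operatorname{rk}(Y)=\operatorname{pd}(Y).$$

Call $s\in S$ *dependent* if $\operatorname{rk}(Y\cup\{s\})<\operatorname{rk}(Y)+1$. Put $i=2Kq+1$. By monotonicity and submodularity, any set of $i$ dependent generators has rank at most
$$\operatorname{rk}(Y)+i(1-1/q)<i .$$
By Lemma 4.2(ii), there are only $o(n)$ dependent generators, uniformly in $Y$.

Suppose the generator underlying $t$ is not dependent. Then it is not in $Y$, so the empty set is not a witness for $\tau=(u,t,v)$. Also $\operatorname{rk}(Z_\tau)=|Z_\tau|-\beta|R[Y]|$. A nonempty witness $Q\subset R$ would be disjoint from $R[Y]$, and would give
$$\operatorname{pd}(Z_\tau\cup\operatorname{supp}Q)\le|Z_\tau|+|\operatorname{supp}Q\setminus Z_\tau|-\beta|R[Y]|-\beta|Q|<\operatorname{rk}(Z_\tau).$$
This is impossible. So the proportion of triples with a witness in $R$ is at most $\varepsilon/2+o(1)$. ∎

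Corners of relators form a tiny fraction of all triples, and the frame depends on $R$. The next lemma deals with both points. We reveal one part of the relators and test the other part against every frame.

**Lemma 4.4.** *Fix $K,M,\varepsilon$. A.a.s. the following holds for every $K$-frame. If a proportion $b$ of all triples have a witness contained in $R$, then the proportion of corners of relators $r\in R$ that have a witness contained in $R\setminus\{r\}$ is at most $9b+\varepsilon$.*

*Proof.* For $P\subset\mathcal W$, let $\operatorname{bad}(r,P)\in[0,6]$ count the corners of $r$ that have a witness contained in $P$. This is increasing in $P$, and $\sum_{r\in\mathcal W}\operatorname{bad}(r,R)\le6b|L|^3$.

Independently colour each relator red with probability $\theta=1/(2M)$, and blue otherwise. Let $R_0$ be the set of blue relators. Put
$$\Sigma=\sum_{r\in R}\operatorname{bad}(r,R\setminus\{r\}),\qquad\Sigma'=\sum_{r\text{ red}}\operatorname{bad}(r,R_0).$$
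Given $R_0$, each other word is a red relator independently, with probability at most $2\theta p$. By (2) and a union bound, with probability $1-\exp(-n^{3d+o(1)})$ every frame satisfies
$$\Sigma'\le2\theta p\sum_{r\in\mathcal W}\operatorname{bad}(r,R_0)+\varepsilon\theta p|\mathcal W|. \tag{10}$$

Now fix $R$ and a frame, and vary only the colouring. We have $0\le\Sigma'\le\Sigma$ and $\mathbb E\Sigma'\ge\theta(1-\theta)^M\Sigma\ge\theta\Sigma/2$. So $\Sigma'\ge\theta\Sigma/4$ with probability at least $\theta/4$.

Suppose $R$ admits a frame with
$$\Sigma>48\,p\,b\,|L|^3+4\varepsilon p|\mathcal W| .$$
Then (10) fails with conditional probability at least $\theta/4$. Such sets $R$ therefore have total probability at most $(4/\theta)\exp(-n^{3d+o(1)})$. For the other sets $R$, divide the reverse inequality by $6|R|=(6+o(1))p|L|^3$. ∎

### 4.3. Proof of Proposition 4.1

Put $M=\lceil4CC_0\rceil$. For each $u$, choose words of length at most $C$ representing $f(u)$ and $g(u)$. Let $W_u$ be the union of their supports and $\operatorname{supp}u$. Apply Lemmas 4.3 and 4.4 with $2C+1$ in place of $C$ and $\varepsilon/10$ in place of $\varepsilon$. We obtain a frame for which all but a proportion $\varepsilon$ of the corners of relators $r$ have no witness contained in $R\setminus\{r\}$.

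Let $A\subset\Gamma$ be the set of elements represented by words of length at most $4C+3M$ supported in $B$. Its size is bounded by a constant $K_0$.

Fix a corner $\tau=(u,t,v)$ of a relator $r$ with no such witness. In particular, $Z_u\cap Z_v=B$ and $\operatorname{supp}t\not\subset Z_u\cup Z_v$. Let $\gamma$ be a geodesic from $f(u)$ to $g(v)$. We show that $\gamma$ meets $A\cup Au$.

Work with chains modulo 2 in the Cayley complex, whose edges are indexed by $\Gamma\times S$ and whose 2-cells are indexed by $\Gamma\times R$. We identify a chain with the set of cells occurring in it. Let $P$ and $P'$ be the chosen paths from 1 to $f(u)$ and to $g(v)$. Their labels lie in $Z_u$ and $Z_v$ respectively. The loop formed by $P$, $\gamma$ and $P'$ has length at most $4C$. By Fact 2.1, there is a 2-chain $z$ with
$$\partial z=P+\gamma+P',\qquad|z|\le M .$$

*Step 1: the filling uses only the expected relators.* Call a relator *new* if it is not in $R[Z_u]\cup R[Z_v]\cup\{r\}$. Call an edge *new* if its label is not in $Z_\tau$. Let $z'$ consist of the cells of $z$ that carry new relators. Let $E$ be the number of new edges lying on cells of $z'$.

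Let $Q_i$ be the set of new relators carried by at least $i$ cells of $z$. It is not a witness, so $|\operatorname{supp}Q_i\setminus Z_\tau|\ge\beta|Q_i|$. Distinct cells carrying the same relator have distinct edges at any fixed position of that relator. So each $s\in\operatorname{supp}Q_i$ labels at least $i$ distinct edges on cells of $z'$. Summing over $i$ gives
$$E\ge\sum_i|\operatorname{supp}Q_i\setminus Z_\tau|\ge\beta\sum_i|Q_i|=\beta|z'| . \tag{11}$$

No new edge lies on $P$, on $P'$, or on a cell of $z\setminus z'$. Hence a new edge belongs to $\partial z'$ if and only if it belongs to $\gamma$.

The chain $\gamma+\partial z'$ has the same boundary as $\gamma$, so it contains a path joining the endpoints of $\gamma$. Since $\gamma$ is a geodesic, $|\gamma+\partial z'|\ge|\gamma|$. Equivalently,
$$|\partial z'\cap\gamma|\le|\partial z'\setminus\gamma| .$$
Now count the $3|z'|$ sides of the cells of $z'$. Each of the $E$ new edges occurs at least twice, unless it lies in $\partial z'\cap\gamma$, in which case it occurs at least once. Each edge of $\partial z'\setminus\gamma$ is not new and occurs at least once. Therefore
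$$3|z'|\ge2E-|\partial z'\cap\gamma|+|\partial z'\setminus\gamma|\ge2E .$$
Since $\beta>3/2$, this and (11) force $z'=\emptyset$. It follows that $\gamma$ has no new edge.

*Step 2: a parity argument.* Let $G$ be the finite graph formed by the paths $P,\gamma,P'$ and the edges of the cells of $z$. It has at most $4C+3M$ edges, all labelled in $Z_\tau$. Let $A_0$ be the set of vertices joined to 1 by a path in $G$ with labels in $B$. Then $1\in A_0\subset A$. Let $\chi:\Gamma\to\mathbb Z/2$ be the indicator of $A_0$.

Define a 1-cochain $\omega$ on $G$ as follows.

* On an edge with label in $Z_u$ and endpoints $h,h'$, its value is $\chi(h)+\chi(h')$.
* On an edge with label in $Z_v$, its value is $0$.
* On an edge reading $t$ from $h$ to $ht$, its value is $\chi(hu^{-1})+\chi(h)$.

The first two rules overlap only on edges labelled in $B$. There they agree, by the definition of $A_0$. The third rule overlaps with neither.

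The cochain $\omega$ vanishes on the boundary of each cell of $z$ whose relator is in $R[Z_u]$ or $R[Z_v]$. A cell carrying $r$ has vertices $h,hu,hv$ for some $h$. Its $u$-edge and its $t$-edge both have value $\chi(h)+\chi(hu)$, and its $v$-edge has value 0. Hence $\omega(\partial z)=0$.

Suppose $\gamma$ misses $A_0\cup A_0u$. Then $\omega(\gamma)=0$, $\omega(P')=0$, and $\omega(P)=\chi(1)+\chi(f(u))=1$. This contradicts $\omega(\partial z)=0$. So $\gamma$ meets $A\cup Au$. ∎

## 5. Proof of Theorem B

We treat the two parts together, putting $H=\Gamma$ in part (a). A cocycle $c$ defines a unitary representation $\sigma_0$ of Γ on $L^2(X\times H)$. In part (a) it also defines a second representation $\sigma_1$. They are given by
$$(\sigma_0(g)\xi)(x,h)=\xi\big(xg,\ c(x,g)^{-1}h\big),\qquad(\sigma_1(g)\xi)(x,h)=\xi\big(xg,\ c(x,g)^{-1}hg\big).$$
Cohomologous cocycles give equivalent representations.

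**Lemma 5.1.** *If $\sigma_0$ has a nonzero invariant vector, then $c(x,g)=a(x)a(xg)^{-1}$ on an invariant set of positive measure, for some measurable $a$. If $\sigma_1$ has one, then $c(x,g)=a(x)\,g\,a(xg)^{-1}$ on such a set.*

*Proof.* Let $\xi$ be the vector, and restrict to the invariant set where $\xi(x,\cdot)\ne0$. Let $F(x)$ be the nonempty finite set on which $|\xi(x,\cdot)|$ is maximal.

For $\sigma_0$ we have $F(x)=c(x,g)F(xg)$. Since $H$ is torsion-free, it acts freely on its nonempty finite subsets. Choose a representative of each orbit, and let $a(x)$ be the element carrying the relevant representative to $F(x)$. Then $a(x)=c(x,g)a(xg)$.

For $\sigma_1$ we have $F(x)=c(x,g)F(xg)g^{-1}$. Hence
$$F(x)^{-1}F(x)=g\,F(xg)^{-1}F(xg)\,g^{-1}.$$
Integrating the uniform measures on these sets gives a finite conjugation invariant measure on Γ. Since Γ is ICC, this measure is supported at 1. So $F(x)$ is a singleton $\{a(x)\}$, and the formula follows. ∎

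**Proposition 5.2.** *A.a.s., for every ergodic p.m.p. action and every cocycle, $\sigma_0$ or $\sigma_1$ has a nonzero invariant vector in case (a), and $\sigma_0$ has one in case (b).*

*Proof.* All constants below are independent of the action and the cocycle. So we use only finitely many a.a.s. properties of $R$.

Assume that $\sigma_0$ has no nonzero invariant vector, and put $T=3T_0$. By Proposition 3.3, we may assume that $|c(x,u)|\le T$ for most $(x,u)$.

*Step 1: corners and independent pairs behave differently.* Let $m_j$ be the probability that $|c(x,w_j)|\le T$, where $x$ has law $\mu$ and $w_j$ is a product of $j$ independent letters of law $\pi$. Then $m_1\ge3/4$. Let $\mathcal B$ be the ball of radius $T$ in $H$. By Lemma 2.3,
$$m_j=\big\langle\sigma_0(\pi)^j\mathbf 1_{X\times\{1\}},\mathbf 1_{X\times\mathcal B}\big\rangle\le(2\lambda)^j|\mathcal B|^{1/2}.$$
Since $|\mathcal B|\le n^{O(1)}$, there is a constant $j_0$ with $m_{j_0}\le1/4$. Put $\varepsilon=1/(4j_0)$ and $C=j_0T$. Some $j$ with $1\le j<j_0$ satisfies $m_j-m_{j+1}\ge2\varepsilon$.

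Let $w$ be a product of $j-1$ independent letters of law $\pi$. For each $(x,w)$, define
$$f(u)=c(x,u),\qquad g(v)=c(x,vw),$$
except that any value of length greater than $C$ is replaced by 1. By the cocycle identity, a replacement occurs at a $\pi$-random letter with probability $o(1)$, on average over $(x,w)$. When there is no replacement,
$$f(u)^{-1}g(v)=c(xu,\,u^{-1}vw).$$
Under $\rho$, the element $u^{-1}vw=tw$ has the law of $w_j$. Under $\pi^2$, it has the law of $w_{j+1}$. Put $E_{f,g}=\{(u,v):\operatorname{dist}(f(u),g(v))\le T\}$. Since $\mu$ is invariant, we get
$$\mathbb E_{x,w}\big[\rho(E_{f,g})-\pi^2(E_{f,g})\big]\ge2\varepsilon-o(1). \tag{12}$$

*Step 2: case (b).* There are $\exp(O(n\log n))$ pairs of maps from $L$ to the ball of radius $C$ in $H$. For each pair, the set $E_{f,g}$ does not depend on $R$. The number of corners of relators with $(u,v)\in E_{f,g}$ is a sum of independent variables in $[0,6]$, with mean at most $6p|L||E_{f,g}|$. By (2) and Lemma 2.2, a.a.s. $\rho(E_{f,g})\le\pi^2(E_{f,g})+\varepsilon$ for all pairs at once. This contradicts (12), and proves the proposition in case (b).

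*Step 3: case (a).* Let $A(x,w)$ be the set given by Proposition 4.1 for $(f,g)$. It depends measurably on $x$, because $(f,g)$ takes finitely many values.

Consider the pairs $(u,v)$ for which some $a\in A(x,w)$ satisfies
$$\operatorname{dist}(f(u),a)+\operatorname{dist}(a,g(v))\le T .$$
They form a union of at most $K_0(T+1)$ rectangles, contained in $E_{f,g}$. By (5), their $\rho$-measure is at most $\pi^2(E_{f,g})+o(1)$. For every other pair in $E_{f,g}$, no geodesic from $f(u)$ to $g(v)$ meets $A(x,w)$.

For $|h|\le T$, let $I(h)$ be the vertex set of a chosen geodesic from 1 to $h$. For $|h|>T$, put $I(h)=\emptyset$. Combine (12), the preceding paragraph and Proposition 4.1, and discard the replacements. With probability at least $\varepsilon-o(1)\ge\varepsilon/2$ over $x$, $w$ and the corner $(u,t,v)$,
$$c(x,u)\,I\big(c(xu,tw)\big)\ \cap\ A(x,w)\,u\ \ne\ \emptyset .$$
Fix $w$ for which this probability is at least $\varepsilon/2$. Substitute $y=xu$, and use $c(x,u)^{-1}=c(y,u^{-1})$. The event becomes
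$$c(y,u^{-1})\,A(yu^{-1},w)\,u\ \cap\ I\big(c(y,tw)\big)\ \ne\ \emptyset . \tag{13}$$

Let $\xi$ be the indicator of $\{(y,h):h\in A(y,w)\}$. Let $\eta_t$ be the indicator of $\{(y,h):h\in I(c(y,tw))\}$. Then $\|\xi\|\le\sqrt{K_0}$ and $\|\eta_t\|\le\sqrt{T+1}$. The inner product $\langle\sigma_1(u^{-1})\xi,\eta_t\rangle$ is the integral over $y$ of the size of the intersection in (13). Hence
$$\mathbb E_\rho\langle\sigma_1(u^{-1})\xi,\eta_t\rangle\ge\varepsilon/2 .$$
If $\sigma_1$ had no nonzero invariant vector, (6) would bound the left side by $3\lambda\sqrt{K_0(T+1)}=o(1)$. So $\sigma_1$ has a nonzero invariant vector. ∎

*Proof of Theorem B.* Let the action be arbitrary. Take a maximal family of disjoint invariant sets of positive measure, on each of which $c$ has one of the permitted forms. This family is countable.

Suppose the complement of its union has positive measure. By Lemma 5.1, the relevant representations $\sigma_i$ over this complement have no nonzero invariant vector. By Lemma 2.3, $\|\sigma_i(\pi)\|\le2\lambda<1$ there. The norm of a direct integral of operators is the essential supremum of their norms. So the same bound holds over almost every ergodic component of the complement. This contradicts Proposition 5.2. ∎

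## 6. Proof of Theorem A

We use two known theorems.

**Reconstruction theorem** (Furman [Fu], Kida [Ki]; for the general form see [BFS, §2] and [GH, §4]). *Let Γ be a countable ICC group. Suppose that every coupling of Γ with itself has a measurable $\Gamma\times\Gamma$-equivariant map to Γ, on which the two factors act by left and right translation. Then every countable group ME to Γ maps to Γ with finite kernel and image of finite index. Moreover, any free ergodic p.m.p. action of a countable group that is stably orbit equivalent to a free ergodic p.m.p. action of Γ is virtually conjugate to it.*

**Uniqueness of Cartan subalgebras** (Popa–Vaes [PV]). *For a free ergodic p.m.p. action of a non-elementary hyperbolic group Γ on $X$, the algebra $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy. Consequently, every free ergodic p.m.p. action with an isomorphic crossed product is orbit equivalent to it.*

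Let $\Omega$ be a coupling of Γ, acting on the right, with a group $H$, acting on the left. Let $X$ be a fundamental domain for $H$, normalized to have measure one. The formula
$$x\cdot g=c(x,g)\,(x*g),\qquad x*g\in X,$$
defines a p.m.p. action $*$ of Γ on $X$ and a cocycle $c$ into $H$.

This cocycle cannot have the form $a(x)a(x*g)^{-1}$ on an invariant set $X_0$ of positive measure. Otherwise $\{a(x)^{-1}x:x\in X_0\}$ would be a Γ-invariant subset of $\Omega$ of finite positive measure. That is impossible, because Γ is infinite and has a fundamental domain.

*Parts 1 and 2.* Take $H=\Gamma$. By Theorem B(a), $c(x,g)=a(x)\,g\,a(x*g)^{-1}$ on almost all of $X$. The map $\Omega\to\Gamma$ given by $hx\mapsto h\,a(x)$ is then equivariant on both sides. The two theorems above give parts 1 and 2.

*Part 3.* Let $\phi:\Gamma_0\to\Gamma$ be a homomorphism, where $\Gamma_0$ has finite index in Γ. Put $X=\Gamma_0\backslash\Gamma$, with base point $x_0$, and choose coset representatives $s(x)$ with $s(x_0)=1$. Then
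$$c(x,g)=\phi\big(s(x)\,g\,s(xg)^{-1}\big)$$
is a cocycle, and $c(x_0,g)=\phi(g)$ for $g\in\Gamma_0$. By Theorem B(a), $\phi$ is trivial or is conjugation by $a(x_0)$. So Γ surjects onto its abstract commensurator. This map is injective because Γ is ICC.

*Independent groups.* By symmetry, assume that the second group $\Gamma'$ has at most as many generators as Γ. By Fact 2.1, a.a.s. $\Gamma'$ is torsion-free and $\delta$-hyperbolic for a constant $\delta$. Condition on $\Gamma'$, and apply Theorem B(b) with $H=\Gamma'$. Every cocycle into $\Gamma'$ has the form excluded above, so no coupling exists. ∎

**Remark.** Both theorems also hold when $R$ is a uniformly random subset of $\mathcal W$ of prescribed size $n^{3d+o(1)}$. Choose $p$ so that this size equals $p|\mathcal W|$. The binomial model produces exactly this size with probability at least $1/n$. Lemmas 2.2 and 4.4, and the estimate in Step 2 of Proposition 5.2, fail with probability $O(n^{-2})$, so they survive the conditioning. Lemma 4.2 uses only that $e$ given words are all relators with probability at most $p^e$, which remains true. Fact 2.1 is known in both models.
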